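\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tO}{\tilde{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lat}{\mathcal{L}}
\newcommand{\Loc}{\mathcal{T}}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\stub}{stub}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\title{Exact Edge Connectivity of Partially Dynamic\\ Weighted Graphs in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of maintaining the exact edge connectivity $\lambda_G$ of a \emph{weighted} dynamic graph $G$.
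We give a randomized algorithm with amortized update time $n^{o(1)}$ for any sequence of edge deletions and weight decreases, and likewise for any sequence of edge insertions and weight increases.
There is no restriction on $\lambda_G$, and a single update may change a weight by a polynomial amount.
To our knowledge, no algorithm with $o(n)$ update time was known in either setting.
The restriction to one direction cannot be dropped, because under SETH the fully dynamic weighted problem requires $n^{1-o(1)}$ time per update.
\end{abstract}

\section{Introduction}\label{sec:intro}

The \emph{edge connectivity} $\lambda_G$ of an undirected weighted graph $G=(V,E,w)$ is the value of its global minimum cut.
For a graph with $n$ vertices and $m$ edges it can be computed in time $\tO(m)$, where $\tO(\cdot)$ suppresses factors polylogarithmic in $n$, and the weights cause no extra difficulty \cite{Kar00}.
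In the dynamic problem, $\lambda_G$ has to be reported after every change to the graph.
The problem is \emph{incremental} if edges are only inserted or made heavier, \emph{decremental} if they are only deleted or made lighter, and \emph{fully dynamic} if both are allowed.

Almost all work on the exact dynamic problem concerns unweighted graphs.
There the incremental problem has polylogarithmic amortized update time \cite{GHT18}.
The fully dynamic problem has update time $\tO(\sqrt n)\cdot\poly(\lambda_G)$ \cite{Tho07,dVC25}, and $n^{o(1)}$ when $\lambda_G$ is below a subpolynomial bound \cite{JST24,EHL26}.
For simple graphs of arbitrary connectivity, update time $\tO(n)$ was obtained in \cite{GHNSTW23}.
Kenneth-Mordoch and Krauthgamer \cite{KK25} improved it to $\tO(\min\{n,n^2/\lambda_G^2\})$ and asked whether $o(n)$ is possible for all $\lambda_G$.
They recently answered this with the bound $\tO(n^{12/13})$ \cite{KK26}.

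For weighted graphs the same question has remained open, even with updates in one direction.
Random sampling reduces weighted graphs to unweighted ones, but it yields only a $(1+\epsilon)$-approximation \cite{Tho07,EHL25,EHL26}.
The closest exact result is a data structure of \cite{KK26}, which is built in time $\tO(m)$, survives a total weight change of a small fraction of $\lambda_G$, and reports $\lambda_G$ in time $\tO(n)$.
On sparse graphs this is no faster than recomputation, and deleting one heavy edge forces a rebuild.
Experience with maximum flow suggests that exactness may be costly.
Its thresholded and approximate decremental versions take almost-linear total time \cite{BCKLMPS24}, whereas maintaining the exact value is conditionally hard \cite{Dah16}.

\subsection{Contributions}

We show that for global minimum cut the exact value can be maintained in almost-linear total time.
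Throughout, weights are nonnegative integers, and both the weights and the number $q$ of updates are at most $\poly(n)$.
An absent edge has weight $0$, and $m\ge n$ bounds the number of edges that are ever present.
We write $\Gamma$ for a factor of the form $2^{O(\log^{3/4}n)}=n^{o(1)}$.
The answers and the time bounds of randomized algorithms hold with high probability, meaning $1-n^{-C}$ for any desired constant $C$.

\begin{theorem}\label{thm:partial}
There is a randomized algorithm that maintains the exact edge connectivity of a weighted graph under $q$ edge deletions and weight decreases in total time $m\Gamma+\tO(q)$.
The same holds for $q$ edge insertions and weight increases.
\end{theorem}

Both statements come from one fully dynamic algorithm.
Fix $\epsilon=1/2000$ and divide an arbitrary update sequence into \emph{phases}.
A phase that starts at connectivity $\lambda_0>0$ ends with the first update after which
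\begin{itemize}
\item $|\lambda_G-\lambda_0|>\epsilon\lambda_0$, or
\item the total weight added and the total weight removed during the phase \emph{both} exceed $\epsilon\lambda_0$.
\end{itemize}
A phase that starts at $\lambda_0=0$ ends when the graph becomes connected.

\begin{theorem}\label{thm:phase}
There is a randomized fully dynamic algorithm that maintains the exact edge connectivity of a weighted graph and spends time $m\Gamma+\tO(q)$ on a phase of $q$ updates.
\end{theorem}

A phase may therefore remove weight far larger than $\lambda_0$, provided that it adds little, or the other way around.
Even for the small total change allowed in \cite{KK26}, the theorem lowers the time per update from $\tO(n)$ to $\tO(1)$, apart from the one-time cost $m\Gamma$.
A short reduction shows that mixing heavy insertions with heavy deletions is hard, and that the cost of a phase is essentially optimal.

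\begin{theorem}\label{thm:lower}
Assume SETH and let $\eta>0$ be a constant.
No fully dynamic algorithm maintains the exact edge connectivity of a weighted graph with preprocessing time $O(m^{2-\eta})$ and amortized update time $O(m^{1-\eta})$, even when $m=\tO(n)$.
\end{theorem}

The algorithms can also list one side $X$ of a minimum cut in time $\tO(|X|)$.
Our analysis assumes an oblivious adversary.
When only $\lambda_G$ is reported, the guarantees extend to an adaptive adversary, since correct answers are determined by the graph.

\subsection{Future Work}

The factor $\Gamma$ comes only from Lemma~\ref{lem:oracle}, which concerns unweighted graphs of polylogarithmic connectivity.
A polylogarithmic bound for that lemma would make the total time $\tO(m+q)$.
It would also be interesting to remove the randomness.
Our theorems do not improve the bound of \cite{KK26} for fully dynamic simple graphs.

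\section{Proof of Main Theorems}\label{sec:main}

We treat separately two questions: which cuts might be minimum, and what their exact values are.
The first tolerates a small error, so it can be answered on a sampled unweighted skeleton \cite{Kar99}.
The usual description of the candidates is a few spanning trees, such that each candidate cuts at most two edges of some tree \cite{Kar00}.
However, one deletion can move a large part of a tree, and recomputing the exact values then takes time proportional to that part.
We use a description in which every vertex moves only a polylogarithmic number of times.

Fix a root $r\in V$, and identify each cut with its side that avoids $r$.
Let $\cut_G(X)$ be the total weight of the edges leaving $X$.

\begin{definition}[Ladder]
A \emph{ladder} consists of a vertex $a\neq r$ and two disjoint lists $\sigma,\tau$ of distinct vertices from $V\setminus\{a,r\}$.
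A \emph{cut of the ladder} is the union of $\{a\}$, a prefix of $\sigma$ and a prefix of $\tau$, where prefixes may be empty.
A \emph{placement} puts one vertex at a given position of one of the lists, removing it from its previous position in this ladder if it had one.
\end{definition}

The first lemma tracks exact values.
It allows updates in both directions.

\begin{lemma}\label{lem:ladder-min}
There is a deterministic data structure that maintains a cut of minimum value among the cuts of a ladder in a weighted graph $G$.
Initialization with empty lists takes time $\tO(1+\deg a)$.
Changing an edge weight takes amortized time $\tO(1)$, and a placement of $v$ takes amortized time $\tO(1+\deg v)$, where $\deg$ counts incident edges.
\end{lemma}

The second lemma supplies the ladders. From now on $\delta=10\epsilon=1/200$.

\begin{lemma}\label{lem:cover}
Let $H$ be an unweighted multigraph on $V$ with $N\le\poly(n)$ edges.
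Suppose that $H$ undergoes edge deletions and remains $c$-edge-connected, for a given $1\le c\le\polylog(n)$.
There is a randomized algorithm with total time $N\Gamma$ that maintains one ladder for each $a\ne r$, starting from empty lists, such that:
\begin{enumerate}
\item after initialization and after each deletion, every cut of $H$ with at most $(1+\delta)c$ edges is a cut of some ladder;
\item every vertex takes part in $O(\log^3n)$ placements in total, over all ladders.
\end{enumerate}
\end{lemma}

These lemmas are proved in Sections~\ref{sec:monge} and~\ref{sec:cover}. We first derive the theorems from them.

\subsection{Proof of Theorems~\ref{thm:partial} and~\ref{thm:phase}}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
At the start of a phase, compute $\lambda_0$ in time $\tO(m)$ \cite{Kar00}.
If $\lambda_0=0$, a dynamic connectivity structure \cite{HLT01} handles the phase.
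Otherwise, scale all weights by a polynomial factor, so that $\epsilon\lambda_0$ is an integer and $p=C\log n/\lambda_0\le1$, where $C$ is a large constant.
Let $\bar G$ be the current graph with weights truncated at $2\lambda_0$.
Truncation does not affect cuts of value below $2\lambda_0$.
Let $G^-$ give each edge the least weight that it has had in $\bar G$ during the phase.
Thus $G^-$ is decremental and $\cut_{G^-}\le\cut_{\bar G}$.

Let $I$ and $D$ be the total weight added and removed in the phase.
An update that would make $\min\{I,D\}>\epsilon\lambda_0$ ends the phase, and we simply start the next one.
Any other increase is performed in one step.
Any other decrease is performed in $O(1)$ steps, each lowering the weight in $\bar G$ by at most $\epsilon\lambda_0$.
After every step, the structures described below return a value that is at least $\lambda_{\bar G}$, and equals it if $\lambda_{\bar G}\le(1+\epsilon)\lambda_0$.
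If the value differs from $\lambda_0$ by more than $\epsilon\lambda_0$, we complete the update and start the next phase.
Otherwise we continue, and after the last step we report the value.
Hence $\lambda_{\bar G}\ge(1-2\epsilon)\lambda_0$ after every step, and
\[
\lambda_{G^-}\ \ge\ \max\{\lambda_{\bar G}-I,\ \lambda_0-D\}\ \ge\ (1-3\epsilon)\lambda_0 .
\]

For each edge $e$ of initial truncated weight $w$, sample each of the indices $1,\dots,w$ independently with probability $p$.
The skeleton $H$ has one copy of $e$ for every sampled index that is at most the weight of $e$ in $G^-$.
It has $\tO(m)$ edges, it is generated in time $\tO(m)$ by sampling the gaps between indices, and it undergoes only deletions.
By Theorem~\ref{thm:karger} and a union bound over the steps, every cut of $H$ is always within a factor $1\pm\epsilon$ of $p$ times its value in $G^-$.
So $H$ stays $c$-edge-connected for $c=\lceil(1-4\epsilon)p\lambda_0\rceil=O(\log n)$.
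Moreover, a cut of value at most $(1+\epsilon)\lambda_0$ in $\bar G$ has at most $(1+\epsilon)^2p\lambda_0\le(1+\delta)c$ edges in $H$.

Run Lemma~\ref{lem:cover} on $H$, run Lemma~\ref{lem:ladder-min} on each ladder with the weights of $\bar G$, and keep the ladder minima in a heap.
The least of them is the value of a cut of $\bar G$.
It equals $\lambda_{\bar G}$ whenever $\lambda_{\bar G}\le(1+\epsilon)\lambda_0$, because a minimum cut is then a cut of some ladder.

A weight change is passed only to the $\tO(1)$ ladders that contain one of its endpoints.
All placements together cost $\sum_v\tO(1+\deg v)=\tO(m)$, where we count all edges ever present.
Lemma~\ref{lem:cover} costs $m\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partial}]
When all updates have the same direction, $\lambda_G$ is monotone.
A phase then ends only when $\lambda_G$ changes by a constant factor or becomes positive.
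Since $\lambda_G$ is an integer of size at most $\poly(n)$, there are $O(\log n)$ phases.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

We reduce from Orthogonal Vectors, as is common for dynamic lower bounds \cite{AV14,Dah16}.
The input is $x_1,\dots,x_t,y_1,\dots,y_t\in\{0,1\}^d$ with $d=\polylog(t)$, and the question is whether some $\langle x_i,y_k\rangle$ is $0$.
Under SETH this needs time $t^{2-o(1)}$ \cite{Wil05}.
Replace each $x$ by $(x,\mathbf 1-x,\mathbf 0,\mathbf 0)$ and each $y$ by $(y,\mathbf 0,\mathbf 1-y,\mathbf 1)$, and let $d$ denote the new dimension.
Inner products are unchanged, every $x_i$ has $d/4$ ones, and every $y_k$ has $d/2$ ones.

Take a path $p_0,\dots,p_t$ with edges of weight $\Lambda=d(2t+2)+1$, and further vertices $z_1,\dots,z_d$.
Set $x_0=x_{t+1}=\mathbf 0$, and join $z_j$ to each $p_i$ with weight $2+x_{i+1}[j]-x_i[j]$.
Then $z_j$ has total weight $2t+2$, of which $2i+x_i[j]$ goes to $\{p_0,\dots,p_{i-1}\}$.

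To test a vector $y$, add weight $2\Lambda$ to $z_jp_t$ if $y[j]=1$, and to $z_jp_0$ otherwise.
A cut of value below $2\Lambda$ contains none of these $d$ edges and exactly one path edge $p_{i-1}p_i$.
The cut so determined has value
\[
\Lambda+\sum_{j:\,y[j]=1}(2i+x_i[j])+\sum_{j:\,y[j]=0}(2t+2-2i-x_i[j])
=\Lambda+d(t+1)-\frac d4+2\langle x_i,y\rangle<2\Lambda .
\]
So $\lambda_G$ reveals $\min_i\langle x_i,y\rangle$.
We then undo the changes and test the next vector.
In total we make $2dt$ updates to a graph with $O(dt)$ edges, which proves the theorem. \qed

\section{Dynamic Minimum Cut of a Ladder}\label{sec:monge}

In this section we prove Lemma~\ref{lem:ladder-min}.
The cut values of a ladder form a Monge matrix, a fact used by static minimum cut algorithms \cite{MN20,GMW21}.
We represent its row and column minima by trees of breakpoints, as in \cite{OvL81,KMNS17}.
The difficulty is that one update can change all of these minima.
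Our additional idea is to store the minimum of a submatrix only when its row breakpoint and its column breakpoint both fall inside it.
These submatrices suffice, and an update affects only $O(\log^2n)$ of them.

\paragraph{The matrix.}
View each list as a sequence of \emph{slots}, some of which may be empty, and identify all vertices outside the ladder with $r$.
To place $v$, remove its edges, create a new slot, move $v$ there, and restore its edges.
It therefore suffices to support weight changes and the creation of an empty slot.

The rows are the prefixes of $\sigma$, the columns are the prefixes of $\tau$, and $f(i,j)$ is the value of the corresponding cut.
Consecutive rows are separated by a slot, and creating a slot duplicates a row. The same holds for columns.
In the order $a,\sigma,\tau,r$, a cut of the ladder is a union of two intervals.
Store each edge as a weighted point whose coordinates are its endpoints.
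Then $f(i,j)$ is a sum of $O(1)$ rectangle sums, and a dynamic range tree \cite{WL85} evaluates it in time $\tO(1)$.
Submodularity of cuts gives
\begin{equation}\label{eq:monge}
f(i,j)+f(i',j')\le f(i,j')+f(i',j)\qquad\text{for } i<i',\ j<j'.
\end{equation}

\paragraph{Breakpoints.}
Keep one balanced binary tree whose leaves are the rows and another whose leaves are the columns, and identify a node with its interval of leaves.
A slot is \emph{inside} a node if the node contains both leaves adjacent to the slot.
Each slot is inside $O(\log n)$ nodes.

Let $A$ be a row node with children $A_0<A_1$, and let $g_b(j)=\min_{i\in A_b}f(i,j)$.
For $j<j'$, apply \eqref{eq:monge} to the row $i$ attaining $g_0(j')$ and the row $i'$ attaining $g_1(j)$.
This gives $g_0(j)+g_1(j')\le g_0(j')+g_1(j)$, so $g_1-g_0$ is nonincreasing.
Hence there is a slot of $\tau$, or an end of $\tau$, with $g_0\le g_1$ to its left and $g_1<g_0$ to its right.
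We store it as the \emph{breakpoint} of $A$.
Internal column nodes store breakpoints in $\sigma$ symmetrically.

A pair $(A,B)$ of an internal row node and an internal column node is \emph{critical} if the breakpoint of each is inside the other.
Every node belongs to $O(\log n)$ critical pairs, which can be listed from its breakpoint.
For each critical pair we store the \emph{position} of a minimum of $f$ on $A\times B$.

\paragraph{Queries.}
To find a minimum on $A\times B$ for arbitrary nodes, proceed as follows.
If $A$ is internal and its breakpoint is not inside $B$, then one child of $A$ is at least as good as the other on every column of $B$, and we replace $A$ by that child.
The symmetric rule applies to $B$.
After $O(\log n)$ steps neither rule applies.
No slot is inside a leaf, so we have reached either a single entry or a critical pair, and in both cases we know the answer.
If $B$ is a leaf, the query uses only breakpoints in the subtree of $A$.
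The query on the two roots gives the minimum cut of the ladder.

\paragraph{Updates.}
When an edge weight changes, call a node \emph{touched} if the slot of an endpoint of the edge is inside it.
When a slot is created, call a node touched if it is new or its subtree changes during insertion and rebalancing.
In both cases $O(\log n)$ nodes are touched.

Suppose the row node $A$ is untouched.
Under a weight change, the change in $f(i,j)$ is the same for all $i\in A$, so the breakpoint of $A$ stays valid.
It also stays valid when a column is duplicated, since both copies lie on the same side of it.
If $A$ and $B$ are both untouched, then $f$ changes by a constant on $A\times B$.
Such a pair keeps its critical status, and its stored position stays valid.

We first recompute the breakpoints of the touched nodes from the bottom up, each by a binary search with single-column or single-row queries.
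We then list the $O(\log^2n)$ critical pairs that contain a touched node, and process them in increasing order of $|A|+|B|$.
For each one we store the better of the answers to the queries $(A_0,B)$ and $(A_1,B)$.
These queries consult only smaller pairs, which are already valid.
The update takes time $\tO(1)$, and Lemma~\ref{lem:ladder-min} follows. \qed

\section{Covering Near-Minimum Cuts by Ladders}\label{sec:cover}

In this section we prove Lemma~\ref{lem:cover}, using the following oracle from Section~\ref{sec:oracle}.
We write $\partial X$ for the set of edges of $H$ leaving $X$, $h(X)=|\partial X|$, and $e(X,Y)$ for the number of edges between disjoint sets $X$ and $Y$.

\begin{lemma}[Separation Oracle]\label{lem:oracle}
For $H$ as in Lemma~\ref{lem:cover}, there is a randomized data structure for the following query.
Given $S,T\subseteq V$ of size $O(c)$ and $\theta\le2c$, decide whether some $X$ satisfies $S\subseteq X\subseteq V\setminus T$ and $h(X)\le\theta$.
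All deletions and $q'\le\poly(n)$ adaptively chosen queries take total time $(N+q')\Gamma$.
\end{lemma}

Call a nonempty $X\subseteq V\setminus\{r\}$ \emph{near-minimum} if $h(X)\le(1+\delta)c$.
A near-minimum set remains so under deletions.
We say that $X$ \emph{splits} $Y$ if both $Y\cap X$ and $Y\setminus X$ are nonempty.
If $h(X)<2c$, then $X$ and $V\setminus X$ induce connected subgraphs, because $H$ is $c$-edge-connected.
We also use the standard identities
\begin{align}
h(X)+h(Y)&=h(X\cap Y)+h(X\cup Y)+2e(X\setminus Y,Y\setminus X),\label{eq:sub}\\
h(X)+h(Y)&=h(X\setminus Y)+h(Y\setminus X)+2e(X\cap Y,V\setminus(X\cup Y)),\label{eq:posi}\\
2e(X,Y)&=h(X)+h(Y)-h(X\cup Y)\qquad\text{for disjoint }X,Y.\label{eq:disj}
\end{align}

\subsection{Sources and Regions}

The next claim is a well-known fact from the theory of near-minimum cuts, see e.g.\ \cite{Ben95,NNI97}.

\begin{claim}\label{cl:three}
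Suppose that $X_1,X_2,X_3$ have a common vertex, and each contains a vertex that lies in neither of the other two.
Then $h(X_1)+h(X_2)+h(X_3)\ge4c$.
\end{claim}
\begin{proof}
Consider the four nonempty sets of vertices with membership patterns $111$, $100$, $010$ and $001$.
Their cuts have total size at least $4c$.
An edge in one of these cuts lies in some $\partial X_i$.
An edge in two of them lies in two of the $\partial X_i$, since any two of the patterns differ in two places.
\end{proof}

\begin{claim}\label{cl:lattice}
Let $\F$ be a nonempty family of near-minimum sets with a common vertex.
The union of $\F$ is the union of at most two members.
Every set $Z$ formed from members by unions and intersections has $h(Z)\le(1+4\delta)c$.
\end{claim}
\begin{proof}
In a minimal subfamily with the same union, each member has a private vertex.
By Claim~\ref{cl:three} there are at most two such members, and this argument works for any sets with $h<4c/3$ and a common vertex.
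Applied to the complements, which share $r$, it shows that any intersection of members is an intersection of two.
By \eqref{eq:sub}, such an intersection has $h\le(1+2\delta)c$.
By distributivity $Z$ is a union of such intersections, and hence of two of them.
Apply \eqref{eq:sub} once more.
\end{proof}

Give each $v\neq r$ an independent integer \emph{level} with $\Pr[\ell(v)\ge i]=2^{-i}$ for $i\ge0$, and set $\ell(r)=\infty$.
Vertices of higher level will act as sinks for those of lower level, in the spirit of \cite{HO94,LP20}.
For each \emph{source} $a\neq r$, define
\[
\F_a=\{X \text{ near-minimum}:\ a\in X \text{ and } \ell(v)\le\ell(a)\text{ for all }v\in X\}.
\]
Every near-minimum set belongs to some $\F_a$.
Let $\Lat_a$ be the closure of $\F_a$ under unions and intersections, and let the \emph{region} $R_a$ be the union of $\F_a$.
All three only grow with time.
The ladder of $a$ will hold the vertices of $R_a$ and will have every member of $\F_a$ as a cut.

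Let $U_i(v)$ be the union of the near-minimum sets that contain $v$ and no vertex of level above $i$.
Then $v\in R_a$ if and only if $a\in U_{\ell(a)}(v)$.

\begin{claim}\label{cl:overlap}
With high probability all finite levels are $O(\log n)$, and every vertex belongs to $O(\log^2n)$ regions.
\end{claim}
\begin{proof}
The first statement is immediate.
For the second it suffices to consider the final graph, which is independent of the levels and has $\poly(n)$ near-minimum sets by Theorem~\ref{thm:karger}.
Given that a set has $t$ vertices of level at least $i$, it has none of level above $i$ with probability $2^{-t}$.
So with high probability, for all $i$, each near-minimum set without levels above $i$ has $O(\log n)$ vertices of level $i$.
By Claim~\ref{cl:lattice} the same holds for $U_i(v)$. Now sum over $i$.
\end{proof}

\subsection{Blocks and Layers}

Fix a source $a$ with $R_a\neq\emptyset$.
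We maintain an ordered partition of $R_a$ into nonempty \emph{blocks} $K_1,K_2,\dots$ such that
\[
P_i:=K_1\cup\dots\cup K_i\in\Lat_a\qquad\text{for all } i\ge1 .
\]
In particular $a\in K_1$.
A block $K_i$ is \emph{thin} if $i\ge2$ and $h(K_i)\le(1+8\delta)c$, and otherwise it is \emph{thick}.
For a thin block let
\[
\Loc(K_i)=\{Z:\ P_{i-1}\subseteq Z\subseteq P_i,\ h(Z)\le(1+4\delta)c\}.
\]
By Claim~\ref{cl:lattice}, this family contains $P_{i-1}$, $P_i$, and $P_{i-1}\cup(X\cap K_i)$ for every $X\in\F_a$.

\begin{claim}\label{cl:chain}
If $K_i$ is thin, then $\Loc(K_i)$ is totally ordered by inclusion.
\end{claim}
\begin{proof}
Suppose $Z,Z'$ are incomparable members.
The sets $Z$, $Z'$ and $V\setminus K_i$ all contain $a$.
The first two have private vertices in $K_i$, and $r$ is private to the third.
Their cuts have total size at most $(3+16\delta)c<4c$, contradicting Claim~\ref{cl:three}.
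\end{proof}

\begin{claim}\label{cl:thin}
Let $X\in\F_a$ and $i\ge2$.
If $K_i\subseteq X$ and $P_{i-1}\not\subseteq X$, or if $K_i\cap X=\emptyset$ and $X\not\subseteq P_i$, then $K_i$ is thin.
\end{claim}
\begin{proof}
Apply \eqref{eq:posi} to $X\cap P_i$ and $P_{i-1}$ in the first case, and to $P_i$ and $X\cup P_{i-1}$ in the second.
Both sets are in $\Lat_a$, one difference is $K_i$, and the other is nonempty.
Hence $h(K_i)\le2(1+4\delta)c-c$.
\end{proof}

Each block is further divided into an ordered sequence of \emph{layers}.
A thick block is a single layer.
A \emph{layer prefix} is the union of all layers up to a given one, and we require that every layer prefix ending in a thin block $K$ belongs to $\Loc(K)$.
The \emph{test family} of a layer is $\F_a$ if the layer is a thick block, and $\Loc(K)$ if it lies in a thin block $K$.
A layer is \emph{stable} if no member of its test family splits it.
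The algorithm keeps all layers stable.
By Claim~\ref{cl:chain}, every $X\in\F_a$ then meets each block in a (possibly empty) initial sequence of its layers.

Blocks change only in two ways: a thick block is divided in two, or a new block is appended.
So thin blocks persist, and consecutive thin blocks stay consecutive.

\subsection{From Layers to a Ladder}

We color the blocks with two colors, subject to the following constraints.
At the first moment when two consecutive blocks $K,K'$ are both thin, we compare $e(K,K')$ with $c/4$.
If it is at least $c/4$, the two blocks must have equal colors from then on, and otherwise they must have different colors.
The constraints lie along a path, so they can always be satisfied.
The two lists of the ladder hold the vertices of $R_a\setminus\{a\}$ of the two colors, sorted by layer, in arbitrary order within a layer.

\begin{lemma}[Correctness]\label{lem:color}
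If all layers are stable and the constraints hold, then every $X\in\F_a$ is a cut of the ladder.
\end{lemma}
\begin{proof}
A layer prefix is a cut of the ladder under any coloring, so assume that $X$ is not one.
Let $K_j$ be the first block not contained in $X$, and let $K_l$ be the last block that meets $X$.
Then $j<l$, and $j\ge2$ because $K_1$ is thick and contains $a$.
All of $K_j,\dots,K_l$ are thin.
For a block split by $X$ this follows from stability, and for the others from Claim~\ref{cl:thin}.

If $Z\in\Lat_a$ is incomparable with $X$, then adding \eqref{eq:sub} and \eqref{eq:posi} gives
\begin{equation}\label{eq:share}
|\partial X\cap\partial Z|\le h(X)+h(Z)-2c\le5\delta c .
\end{equation}
It follows that $X$ does not split $K_i$ for $j<i<l$.
Otherwise $e(K_i\cap X,K_i\setminus X)\ge c/2-4\delta c$ by \eqref{eq:disj}, and these edges violate \eqref{eq:share} for $Z=P_{i-1}\cup(X\cap K_i)$.

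Put $A_j=K_j\setminus X$, $A_l=K_l\cap X$, and $A_i=K_i$ for $j<i<l$.
Each $A_i$ is nonempty and lies on one side of $X$.
Fix $j\le i<l$.
We show that $K_i$ and $K_{i+1}$ have equal colors exactly when $A_i$ and $A_{i+1}$ lie on the same side of $X$.
The sets $P_i\setminus A_i$ and $P_i\cup A_{i+1}$ belong to $\Lat_a$, so \eqref{eq:disj} gives
\begin{equation}\label{eq:half}
e(A_i,V\setminus P_i)\ge c/2-2\delta c,\qquad e(P_i,A_{i+1})\ge c/2-2\delta c .
\end{equation}
For the same reason, every block other than $K_1$ has at least $c/2-2\delta c$ edges to the earlier blocks, and at least as many to the remaining vertices of $V$.

\emph{Same side.}
The set $P_i$ splits both sides of $X$.
By \eqref{eq:disj}, at least $c/2-\delta c$ edges of $\partial P_i$ lie within the side that avoids $A_i\cup A_{i+1}$.
So at most $c/2+5\delta c$ edges of $\partial P_i$ touch $A_i\cup A_{i+1}$.
By \eqref{eq:half} and inclusion--exclusion, $e(A_i,A_{i+1})\ge c/2-9\delta c>c/4$.
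This count was at least as large when the constraint was created, so the colors are equal.

\emph{Opposite sides.}
Now $e(A_i,A_{i+1})\le5\delta c$, by \eqref{eq:share} with $Z=P_i$.
Among the at most $(1+8\delta)c$ edges of $\partial K_i$, at least $c/2-2\delta c$ go to $P_{i-1}$, and at least as many go from $A_i$ to $V\setminus P_i$.
Hence $e(K_i\setminus A_i,V\setminus P_i)\le12\delta c$.
Symmetrically $e(P_i,K_{i+1}\setminus A_{i+1})\le12\delta c$, and therefore $e(K_i,K_{i+1})\le29\delta c$.
A thin block loses at most $8\delta c$ boundary edges in its lifetime, since $h(K_i)\ge c$ always.
When the constraint was created the count was thus at most $37\delta c<c/4$, so the colors differ.

Consequently $K_j$ and $K_l$ have different colors, and a block strictly between them lies in $X$ exactly when it has the color of $K_l$.
Blocks before $K_j$ lie in $X$, and blocks after $K_l$ avoid it.
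In $K_j$ and in $K_l$ the set $X$ takes an initial sequence of layers.
So $X$ takes a prefix of each list.
\end{proof}

\subsection{Maintaining the Layers}

For each level $i$, run Lemma~\ref{lem:oracle} on the graph obtained from $H$ by merging all vertices of level above $i$ into $r$.
This graph is $c$-edge-connected.
For each source, store the ordered layers, the ordered thick blocks, the layer of each vertex, and the $O(c)$ edges of $\partial Q$ for every layer prefix $Q$.

One oracle query decides whether a test family has a member that contains $O(1)$ given vertices and avoids $O(1)$ others.
For $\F_a$, use the oracle of level $\ell(a)$, adding $a$ to $S$ and $r$ to $T$.
For $\Loc(K_i)$ the given vertices lie in $K_i$.
We use the same oracle with $\theta=(1+4\delta)c$, adding to $S$ the endpoints in $P_{i-1}$ of the edges of $\partial P_{i-1}$, and adding to $T$ the endpoints outside $P_i$ of the edges of $\partial P_i$.
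Every suitable member satisfies this query.
Conversely, if $X$ satisfies it, then the boundary of $P_{i-1}\cup(X\cap K_i)$ is contained in $\partial X$, so this set is a suitable member.

\paragraph{Refining a layer.}
Let $L=Q'\setminus Q$ be a layer, where $Q$ is the preceding layer prefix or is empty.
The \emph{portals} of $L$ are its vertices incident to $\partial Q\cup\partial Q'$, together with $a$ if $Q=\emptyset$.
Suppose that $Q\subsetneq Z\subsetneq Q'$, $a\in Z$ and $h(Z)<2c$.
Since $Z$ and $V\setminus Z$ are connected, every component of $H[L\cap Z]$ and of $H[L\setminus Z]$ contains a portal.
This applies to $Z=Q\cup(X\cap L)$ whenever a member $X$ of the test family splits $L$.
So $L$ is unstable exactly when some member contains a portal $x$ and avoids a portal $y$.

The procedure $\textsc{Refine}(L)$ checks this with $O(c^2)$ queries, and returns if $L$ is stable.
Otherwise, let $U$ be the union of all members that contain $x$ and avoid $y$.
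Membership of a vertex of $L$ in $U$ takes one query.
Replace $L$ by $L\cap U$ followed by $L\setminus U$.
If $L$ was a thick block, the new prefix $Q\cup(U\cap Q')$ is in $\Lat_a$, and the two parts become blocks.
If $L$ was in a thin block $K$, the new prefix is $U$ itself, which is in $\Loc(K)$ by Claim~\ref{cl:chain}.
Then refine both parts recursively.

To carry out the division, run two graph searches in lockstep from the portals, one in $L\cap U$ and one in $L\setminus U$.
Each spends $d(v)$ steps on a vertex $v$, where $d(v)$ is its initial degree in $H$.
Stop when one search ends, and relabel the part that it found, which has at most half of the total $d$-value of $L$.
The boundary of the new prefix is obtained from the edges of this part and from $\partial Q$ and $\partial Q'$.
For each source, a vertex is in the relabeled part $O(\log n)$ times.

\paragraph{Extending a region.}
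Membership in the current $R_a$ takes one query, and $R_a$ is connected.
So the new vertices of $R_a$ are found by a search from the boundary of the old region, or from $a$ if the old region was empty.
The search makes $O(c)$ queries plus $O(d(v))$ for each new vertex $v$.
If there are new vertices, append them as one block and refine it.
Initialization performs this step for every source.

\paragraph{Finding the affected sources.}
When an edge $uv$ is deleted, a source $a$ is \emph{affected} if the new region $R_a$ contains $u$ or $v$.
For the other sources, neither $\F_a$ nor any $\Loc(K)$ changes.
To list the affected sources, we list the vertices of level $i$ in $U_i(u)$ and in $U_i(v)$, for each $i$.

Consider $U=U_i(u)$ and assume it is nonempty.
Membership in $U$ takes one query, and $h(U)<2c$.
Maintain a spanning forest of $H$ with top trees \cite{HLT01,AHLT05}.
The forest path from $u$ to $r$ starts in $U$ and ends outside it, so binary search finds an edge of $\partial U$ with $O(\log n)$ queries.
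Delete this edge temporarily from the connectivity structure, and repeat until $u$ and $r$ are disconnected.
This takes fewer than $2c$ rounds.
Since $U$ and $V\setminus U$ are connected, the component of $u$ is then exactly $U$.
List its vertices of level $i$ in time $\tO(1)$ each, and restore the deleted edges.

\paragraph{Updating an affected source.}
Update the stored boundaries, and check whether the blocks of $u$ and $v$ have become thin. Then do the following.
\begin{enumerate}
\item Extend the region.
\item Refine every layer in the \emph{span}, which runs from the layer of $u$ to the layer of $v$ inclusive.
An endpoint outside $R_a$ is treated as lying in the last layer.
\item Go through the thick blocks to the right of the span in order, refining each one, and stop at the first that was already stable.
Do the same to the left.
\end{enumerate}
Steps 2 and 3 range over the layers as they are after Step 1.

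\begin{lemma}\label{lem:stable}
After these steps all layers are stable.
\end{lemma}
\begin{proof}
Refining produces stable layers, so it suffices to show that every layer $L=Q'\setminus Q$ that is unstable after Step 1 gets refined.
A block that has just become thin is in the span.
Any other such $L$ was stable before the deletion, with the same type of test family.
So it is split by a new member $X$, and $uv$ left $X$; say $u\in X$ and $v\notin X$.

If $L$ lies in a thin block, then $Q\subset X\subset Q'$ by Claim~\ref{cl:chain}.
Thus $u\in Q'$ and $v\notin Q$, and $L$ is in the span.
Now let $L$ be a thick block outside the span, and let $K$ be a thick block between the span and $L$.
Some vertex before $K$ is outside $X$, and some vertex after $K$ is in $X$.
Indeed, if $L$ is on the right take $v$ and a vertex of $L\cap X$, and if it is on the left take a vertex of $L\setminus X$ and $u$.
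By Claim~\ref{cl:thin}, $X$ splits $K$.
So Step 3 does not stop before it reaches $L$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Item 1 follows from Lemmas~\ref{lem:color} and~\ref{lem:stable}.

Placements occur in three ways.
A vertex is placed when it joins a region.
When a layer is divided, both parts keep its color, and the relabeled part is moved to the appropriate end of the layer.
Finally, a new color constraint joins two runs of consecutive thin blocks.
If it is violated, we flip all colors in the run with fewer vertices and move these vertices.
So each vertex is placed $O(\log n)$ times per region, and Claim~\ref{cl:overlap} gives item 2.

By Claim~\ref{cl:overlap}, $\tO(n)$ layers are ever created, all searches make $\tO(N)$ queries, and a deletion affects $\tO(1)$ sources.
Consider Step 2 for an affected source.
Every layer of the span except the last ends a prefix that either was just created or has just lost the boundary edge $uv$.
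A prefix loses at most $2c$ boundary edges in total.
In Step 3, all but two of the calls divide a layer.
Hence there are $\tO(N)$ calls to \textsc{Refine}.
Altogether we make $\tO(N)$ oracle queries and spend $\tO(N)$ further time.
\end{proof}

\section{The Separation Oracle}\label{sec:oracle}

In this section we prove Lemma~\ref{lem:oracle}.
The dynamic $s$--$t$ connectivity structure of \cite{JS21} allows only $c=(\log n)^{o(1)}$, which is too small for a skeleton.
We therefore assemble a structure from known ideas: the expander hierarchy \cite{GRST21,JS21}, splitting clusters along boundary-sparse cuts \cite{HLRW24,EHL25,EHL26}, local random contraction \cite{NS23}, and cut covering \cite{KW20}.
Each randomized subroutine uses fresh randomness and succeeds with high probability on every input, so adaptive queries cause no difficulty.

Let $\kappa=2c$ and $\phi=2^{-\log^{3/4}n}$, and write $\rho$ for a factor of the form $2^{O(\sqrt{\log n})}$.
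A \emph{pin} is attached to one vertex and asks it to be inside, or outside, a set.
The \emph{cost} of a vertex set in a multigraph $J$ with pins is the number of edges leaving it plus the number of pins it violates.
Let $\val(J)$ be the minimum cost, truncated at $\kappa+1$.
To answer a query, attach $\kappa+1$ suitable pins to each vertex of $S$ and of $T$, compare $\val$ with $\theta$, and remove the pins.
There are never more than $O(c^2)$ pins.

\begin{lemma}\label{lem:level}
Let $J$ have at most $M$ edges and pins, where $\phi^{-2}\le M\le\poly(n)$.
Suppose that $J$ receives $t$ insertions and deletions of edges and pins, in batches, and that initially and after every batch it is $c$-edge-connected and has $O(c^2)$ pins.
In total time $(M+t)\Gamma$ one can maintain a contraction $J'$ of $J$ with the same pins and with $\val(J')=\val(J)$.
It has at most $\rho\phi M$ edges and pins, and undergoes at most $\rho(\phi M+t)$ updates.
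\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:oracle}]
Contraction preserves $c$-edge-connectivity, so we can apply Lemma~\ref{lem:level} to its own output.
After $O(\log^{1/4}n)$ applications the size is at most $\phi^{-2}$, and there we compute $\val$ by a maximum flow at each query.
The number of updates grows by a factor of $\rho^{O(\log^{1/4}n)}=\Gamma$ in total.
\end{proof}

To prove Lemma~\ref{lem:level}, we rebuild from scratch whenever the number of updates since the last rebuild exceeds $\phi M$.
It suffices to show that one such \emph{epoch} takes time $M\Gamma$ and makes $\rho\phi M$ updates to $J'$, including those that construct it.

During an epoch some edges become \emph{exposed}, and they stay exposed until they are deleted.
Inserted edges are exposed at once.
The other edges are \emph{inner}, and the connected components of the inner edges are the \emph{clusters}.
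A \emph{stub} is a pin or an end of an exposed edge.
For a vertex set $Y$, let $\inn(Y)$ count the inner edges leaving $Y$, let $\stub(Y)$ count the stubs in $Y$, and let $\vol(Y)$ be the sum of the inner degrees in $Y$.
Every nonempty proper subset $Y$ of the vertices satisfies
\begin{equation}\label{eq:deg}
\inn(Y)+\stub(Y)\ge c .
\end{equation}

\subsection{Keeping Clusters Inside Expanders}

The next claim is the multi-level pruning argument of \cite{GRST21}, which we include for completeness.

\begin{claim}\label{cl:expander}
There is $\nu=\rho/\phi$ for which the following property can be maintained during an epoch, in time $M\Gamma$, by exposing $\rho\phi M$ edges.
For every set $X$ of cost at most $\kappa$ and every cluster $C$, one of $C\cap X$ and $C\setminus X$ has volume at most $\nu$.
Exposing further edges preserves the property.
\end{claim}
\begin{proof}
Consider only the edges present at the start of the epoch.
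Let $\beta=\lceil2^{\sqrt{\log n}}\rceil$, $\xi=\lceil\log_\beta M\rceil$ and $\phi_j=\phi/6^{\xi-j}$.
We keep vertex partitions $D_\xi,\dots,D_0$, where the parts of $D_j$ induce $\phi_j$-expanders at the time it is computed.
The partition $D_\xi$ is computed once by Theorem~\ref{thm:sw}(a).
For $j<\xi$, in decreasing order of $j$, we recompute $D_j$ after every $\beta^j$ deletions.
It is obtained from $D_{j+1}$ and the at most $\beta^{j+1}$ deletions made since $D_{j+1}$ was computed.

Suppose a part of $D_{j+1}$ with $k$ edges has received $b>0$ of these deletions.
If $b\le\phi_{j+1}k/10$, prune it by Theorem~\ref{thm:sw}(b) and decompose the pruned set by Theorem~\ref{thm:sw}(a).
Otherwise decompose the whole part.
In both cases we decompose a graph with $O(b/\phi_j)$ edges, using parameter $\phi_j$.
So we cut $\tO(b)$ edges and spend time $\tO(b/\phi_j^2)$.
We store $D_j$ as a list of changes to $D_{j+1}$, and undo them before the next recomputation.

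Expose every edge that is ever cut.
There are $\tO(\xi\beta\phi M)=\rho\phi M$ such edges.
Every cluster lies in a part of $D_0$, which is a $\phi_0$-expander at the current time.
A cut with at most $\kappa$ edges in that part has a side of volume at most $\nu:=\kappa/\phi_0$.
\end{proof}

\subsection{Splitting the Clusters}

A cluster is \emph{large} if its volume exceeds $\nu$, and \emph{small} otherwise.
A small cluster with at most $3\kappa$ stubs is \emph{narrow}.
A set $Y$ is \emph{loose} if $\vol(Y)\le\nu$, $\inn(Y)\le\kappa$ and $\inn(Y)<\stub(Y)$.
After each batch we apply the following rules for as long as possible.
\begin{itemize}
\item[(R1)] If a large cluster contains a loose set $Y$, expose the inner edges leaving $Y$.
\item[(R2)] If a small cluster $C$ that is not narrow contains a set $Y$ with $\inn(Y)\le\kappa$ and $\inn(Y)<\min\{\stub(Y),\stub(C\setminus Y)\}$, expose the inner edges leaving $Y$.
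\end{itemize}

\begin{claim}\label{cl:rules}
In an epoch the rules are applied $\rho\phi M$ times, and they can be implemented in time $M\Gamma$.
\end{claim}
\begin{proof}
Give a cluster $C$ potential $\stub(C)$ if it is large, and $\max\{0,\stub(C)-3\kappa\}$ if it is small.
Breaking a cluster into components, or lowering its volume, does not raise the total.
Stubs created outside the rules raise it by $\rho\phi M$ altogether.

Consider a rule applied with $x=\inn(Y)\le\kappa$.
Rule (R1) changes the total by at most
\[
x-\stub(Y)+\max\{0,\stub(Y)+x-3\kappa\}<0.
\]
After (R2), each side has fewer stubs than $C$ had.
If both sides have more than $3\kappa$ stubs, the change is at most $2x-3\kappa<0$.
Otherwise only one side contributes, and the total again drops.
This bounds the number of applications.

For the implementation, keep the clusters in a dynamic connectivity structure.
Examine every vertex at the start of the epoch, and again after each change to its inner edges or stubs.
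This makes $O(M)+\rho\phi M$ examinations, and we show that each takes time $\poly(\nu)=\Gamma$.

Suppose the examined vertex $v$ is in a small cluster that is not narrow.
If the cluster has an inner cut with fewer than $c/2$ edges, that cut satisfies (R2) by \eqref{eq:deg}.
Otherwise we enumerate all its inner cuts with at most $\kappa=2c$ edges, using Theorem~\ref{thm:karger}, and test each one.

Suppose $v$ is in a large cluster.
Give the inner edges independent random priorities, drawn as the edges are encountered.
Grow a set from $v$ by Prim's algorithm while its volume is at most $\nu$, and apply (R1) if the set becomes loose.
We claim that if $v$ lies in an inclusion-minimal loose set $Y$, then this succeeds with probability at least $1/\poly(\nu)$.
The examination repeats the trial $\poly(\nu)$ times.

By minimality $Y$ is connected by inner edges, since $\inn$ and $\stub$ are additive over components.
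Also, every nonempty $Y'\subsetneq Y$ has $\inn(Y')>\kappa$ or $\inn(Y')\ge\stub(Y')$, so $\inn(Y')\ge c/2$ by \eqref{eq:deg}.
Scan the inner edges incident to $Y$ in order of priority, contracting those within $Y$.
When $k\ge2$ groups remain, at least $\max\{1,c(k-4)/4\}$ edges join different groups, while at most $2c$ edges leave $Y$.
So $Y$ becomes one group before any leaving edge is scanned with probability at least
\[
(2c+1)^{-3}\prod_{k=5}^{|Y|}\frac{k-4}{k+4}=\Omega(c^{-3}\nu^{-8}).
\]
In this event Prim's algorithm spans $Y$ before leaving it, which proves the claim.

Finally, suppose a large cluster still contains a minimal loose set $Y$ when no examination is pending.
Some $v\in Y$ was examined after the last change to $Y$.
That examination would have moved $v$ into a small cluster, a contradiction.
\end{proof}

\subsection{The Contraction}

\begin{proof}[Proof of Lemma~\ref{lem:level}]
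In each narrow cluster, apply Theorem~\ref{thm:kw} with the stubs as terminal edges.
It selects $O(\kappa^3)$ inner edges in time $\poly(\nu)$.
Form $J'$ by contracting all unselected inner edges of $J$ and discarding loops.
In particular, every cluster that is not narrow becomes a single vertex.

Clearly $\val(J')\ge\val(J)$.
For the converse, let $X$ have cost at most $\kappa$.
We modify $X$ in one cluster $C$ at a time, without increasing its cost, until it cuts no contracted edge.
If $C$ is large, one side $Y\in\{C\cap X,C\setminus X\}$ has volume at most $\nu$, by Claim~\ref{cl:expander}.
Since (R1) does not apply, $\stub(Y)\le\inn(Y)$.
If $C$ is small and not narrow, one side $Y$ satisfies the same inequality, since (R2) does not apply.
In both cases, moving $Y$ to the other side saves $\inn(Y)$ and costs at most $\stub(Y)$.
If $C$ is narrow, label each stub by the current side of its vertex, and replace $X\cap C$ by an optimal set for these labels that cuts only selected inner edges.
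The number of inner edges now cut in $C$, plus the number of stubs whose vertex changed side, is at most the number of inner edges cut in $C$ before.
So the cost does not increase, and $\val(J')=\val(J)$.

By Claims~\ref{cl:expander} and~\ref{cl:rules}, an epoch creates $\rho\phi M$ stubs.
This also bounds the number of clusters and of changes to clusters.
Whenever a narrow cluster appears, changes or disappears, we replace its part of $J'$ with $O(\kappa^3)$ updates.
When any other cluster breaks in two, we move the stubs of the side with fewer stubs to a new vertex of $J'$.
The potential $\sum_C\stub(C)\log\stub(C)$ shows that this takes $O(\log n)$ moves per stub created.
Hence $J'$ has size $\rho\phi M$ and receives $\rho\phi M$ updates in the epoch, which takes time $M\Gamma$.
\end{proof}

\appendix
\section{Known Results Used in the Proofs}

The graphs below have size at most $\poly(n)$.
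Failure probabilities are inverse polynomial in $n$, at the price of factors polylogarithmic in $n$.

\begin{theorem}[\cite{KS96,Kar99}]\label{thm:karger}
Let a multigraph have edge connectivity $\lambda>0$.
\begin{enumerate}
\item[(a)] For every constant $\alpha$, the cuts with at most $\alpha\lambda$ edges are polynomially many, and they can be listed in randomized time polynomial in the size of the graph.
\item[(b)] Suppose each edge is kept independently with probability $p\ge C\epsilon^{-2}\log n/\lambda$, for a large enough constant $C$.
Then with high probability every cut is within a factor $1\pm\epsilon$ of its expected size.
\end{enumerate}
\end{theorem}

A multigraph is a \emph{$\psi$-expander} if the size of every cut is at least $\psi$ times the smaller of the degree sums of its two sides.

\begin{theorem}[\cite{SW19}]\label{thm:sw}
Let $0<\psi<1$, and consider a multigraph with $k$ edges.
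\begin{enumerate}
\item[(a)] In randomized time $\tO(k/\psi)$, its vertices can be partitioned into sets that induce $\psi$-expanders, with $\tO(\psi k)$ edges between different sets.
\item[(b)] Suppose it is a $\psi$-expander given by adjacency lists, and $b\le\psi k/10$ edges are deleted.
In time $\tO(b/\psi^2)$ one can find a vertex set of degree sum $O(b/\psi)$, with $O(b)$ edges leaving it, whose complement induces a $(\psi/6)$-expander.
\end{enumerate}
\end{theorem}

The last statement is the cut-covering theorem of \cite{KW20}, applied to the line graph.

\begin{theorem}[\cite{KW20}]\label{thm:kw}
Given a multigraph with $b$ terminals of degree one, a set of $O(b^3)$ edges can be found in randomized polynomial time that contains, for every bipartition of the terminals, a minimum edge cut separating the two classes.
\end{theorem}

\end{document}
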